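\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Tone}{\mathbf{T}^{(1)}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\ov}{\overline}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\val}{val}
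\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Weight one forms of level $Np^\infty$]{Weight one forms of level $Np^\infty$ and Galois representations split at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a control theorem for classical cusp forms of weight one, torsion classes included, as the power of $p$ in the level grows. With no assumption on the residual representation, their Hecke algebra is the coordinate ring of the intersection of the ordinary eigencurve with its image under a companion involution. It follows that an ordinary newform of any weight $k\geq 2$ is split at $p$ exactly when it is a weight one form modulo every power of $p$, and that the $p$-torsion in weight one cohomology obeys a formula of Iwasawa type. Under the Taylor--Wiles hypotheses we identify this Hecke algebra with the universal ring for deformations of arbitrary $p$-adic weight that are split at $p$, and we compute the order of the torsion from the local extension class of the Hida family.
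\end{abstract}

\maketitle

\section{Introduction}

Let $\rho:G_\Q\to\GL_2(\ov\Q_p)$ be an irreducible representation attached to an ordinary $p$-adic eigenform of tame level $N$, where $p\geq5$. On a decomposition group $D_p$ it is an extension of one character by another, and one would like to know when this extension splits. In weight one this happens exactly when the form is classical, by work of Buzzard--Taylor \cite{BT}, Buzzard \cite{Buz}, Pan \cite{Pan} and others (see \cite{Luo} for a statement without residual hypotheses). Calegari and Geraghty \cite{CG} proved an integral refinement for Katz forms of level prime to $p$. Berger and Klosin \cite{BK} proved one for certain residually reducible representations, identifying a ring of split weight one deformations with a Hecke algebra of CM forms. In weight $k\geq2$ Greenberg's conjecture predicts that only CM forms are split at $p$. This is open; see \cite{GV} and \cite{CWE} for partial results.

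In this article we show that the split representations of \emph{all} $p$-adic weights are governed by classical forms of weight one, provided one allows the level to be divisible by arbitrary powers of $p$ and keeps track of torsion. Torsion is essential, because in characteristic zero every weight one eigenform of level $Np^r$ whose character is primitive at $p$ is dihedral once $r$ is large.

We now describe the results. Hida's cuspidal ordinary Hecke algebra $\T$ is the quotient of an abstract Hecke algebra $\HH$ by an ideal $\fI$. The algebra $\HH$ has an involution $\iota$ which sends weight $k$ to weight $2-k$ and exchanges the roles of the two characters at $p$. Put
$$\Tone=\HH/(\fI+\iota\fI).$$
For a character $\psi$ of conductor $p^r$ with $r\geq2$, we define a coherent sheaf $\mL_\psi$ of weight one cusp forms with character $\psi$ on an integral model $\mX$ of the modular curve of level $\Gamma_1(N)\cap\Gamma_0(p^r)$. Here $\mX$ is a scheme over the ring of integers $\Oo$ of a finite extension $E$ of $\Q_p$. Our main result (Theorem \ref{control}) gives an isomorphism
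\begin{equation}\label{intro}
H^0(\mX,\mL_\psi\otimes E/\Oo)\cong\Hom_\Oo(\Tone\otimes_{\psi}\Oo,E/\Oo).
\end{equation}
It also allows congruences between forms with different characters, in the manner of Katz's divided congruences \cite{Katz}. One then obtains a module $S_\infty$ of weight one forms of level $Np^\infty$ on which $\Tone$ acts faithfully. No maximal ideal is excluded, so the theorem covers Eisenstein ideals and those that are not $p$-distinguished.

The theorem has two unconditional consequences. First, the Fitting ideal of the torsion in $H^1(\mX,\mL_\psi)$ has $p$-adic valuation
$$\mu+\frac{\lambda}{p^{r-2}(p-1)}$$
for large $r$, with integers $\mu,\lambda\geq0$ depending only on $N$ and the reduction of $\psi$ (Corollary \ref{growth}). In particular this valuation is bounded, although the genus grows like $p^r$. Second, an ordinary newform of weight $k\geq2$ is split at $p$ if and only if it occurs in $S_\infty$ modulo every power of $p$, and $\lambda$ bounds the number of counterexamples to Greenberg's conjecture in the corresponding class of weights (Corollary \ref{greenberg}).

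Now let $\rho_0$ be a residual representation which is split at $p$ and satisfies the Taylor--Wiles hypotheses. Let $R^{\rm split}$ be the universal ring for its deformations that are split at $p$, with no condition on the determinant. We prove in Theorem \ref{RT} that
$$R^{\rm split}\cong\Tone_\fm .$$
If $\rho_0$ is not dihedral, the $\fm$-part of \eqref{intro} has order $\#\Oo/\psi(\mZ)$ for every $\psi$ in the relevant residue class. Here $\mZ$ is a single power series, the norm of the local extension class of the Hida family (Theorem \ref{order}). Its $\lambda$-invariant counts the split lifts of $\rho_0$ of all $p$-adic weights.

The closest earlier result is Buzzard's gluing theorem \cite{Buz}, which gives \eqref{intro} on eigenforms of characteristic zero. Ghate and Vatsal \cite{GV} had the idea of applying it to all weight one specialisations of a split Hida family. In our language this detects the components of $\Tone$ that dominate weight space. The split points of isolated weight, among them any counterexample to Greenberg's conjecture, are visible only in torsion. Modulo $p$, the ring $\Tone$ parametrises the companion forms of Gross \cite{Gross} and Coleman--Voloch \cite{CV}. The ring $R^{\rm split}$ with variable weight was studied for residually CM representations in \cite{CWE}.

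The proof of the control theorem uses neither analytic continuation nor patching. We first show that on $\mL_\psi$ both $U_p$ and its inverse are integral (Proposition \ref{valuations}). Every torsion class is therefore ordinary and has a companion. Conversely, a companion pair defines a section over the ordinary locus that is fixed by a power of $U_p$. The key point is that $U_p$ has no non-zero periodic vector on the module of polar parts at the supersingular points (Proposition \ref{noperiodic}), so this section has no poles. The dynamics of $U_p$ is used in a related way by Kassaei \cite{Kas} and by Boxer--Pilloni \cite{BP}.

We do not prove Greenberg's conjecture. Our results turn it into the statement that $\Tone$ has no non-CM classical point of weight at least two, but they do not locate the zeros of $\mZ$. Nor do we prove that the $\mu$-invariant of $\mZ$ vanishes. The residual hypotheses in section \ref{RTsection} are needed because we use Wiles' description of $\T$ as a deformation ring.

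\section{Meromorphic forms of weight one}

\subsection{Notation}
Let $p\geq5$ be a prime and $N\geq5$ an integer prime to $p$. Fix an isomorphism $\ov\Q_p\cong\mathbf C$. We call a finite order character $\psi$ of $\Z_p^\times$ \emph{wild} if its conductor is $p^r$ with $r\geq2$. We write $E$ for a finite extension of $\Q_p$ containing $\sqrt p$ and the $Np^r$-th roots of unity for all conductors $p^r$ under consideration. Let $\Oo$, $\varpi$, $\F$ be its ring of integers, a uniformizer and its residue field.

For a real matrix $\gamma=\mat abcd$ of positive determinant put
$$F|\gamma=(\det\gamma)^{1/2}(cz+d)^{-1}F(\gamma z).$$
Let $G=\{g\in\GL_2(\Q_p):\det g\in p^\Z\}$. The elements of $G\cap\GL_2(\Z[1/p])$ congruent to $\mat1*0*$ modulo $N$ form a dense subgroup. This subgroup acts on the meromorphic weight one forms for the groups $\Gamma_1(N)\cap\Gamma(p^n)$, $n\geq0$, and the action extends to a smooth right action of $G$. It commutes with the diamond operators $\langle d\rangle$, $d\in(\Z/N\Z)^\times$, and the scalar matrix $p$ acts as $Z:=\langle p\rangle$.

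A meromorphic form is a quotient of two holomorphic ones. We take its $q$-expansion in the field of series $\sum a_\nu q^\nu$, where the $\nu$ have bounded denominator and the $a_\nu$ lie in a finite extension of $\Q_p$, are bounded, and tend to $0$ as $\nu\to-\infty$. Put $v(F)=\min_\nu\val_p(a_\nu)$.

We use the following facts from \cite[Chapters 12--13]{KM}. The components of the special fibre of the connected modular curve of level $\Gamma_1(N)\cap\Gamma(p^n)$ are Igusa curves. They are permuted transitively by $\SL_2(\Z_p)$, and the one through $\infty$ is stabilised exactly by the matrices that are upper triangular modulo $p^n$. The number $v(F)$ is the order of $F$ along this component. In particular $v$ is invariant under the $\langle d\rangle$, and
\begin{equation}\label{borel}
v\left(F\big|\mat xy0t\right)=v(F)+\tfrac12\val_p(x/t)\qquad\text{for }\mat xy0t\in G.
\end{equation}

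Let $\psi$ be wild of conductor $p^r$, and let $K_0\subset\SL_2(\Z_p)$ consist of the matrices $\mat abcd$ with $p^r\mid c$. Write $M_\psi$ for the space of meromorphic forms $F$ defined over $E$ with $F|\mat abcd=\psi(d)F$ on $K_0$. Put
$$\beta_j=\mat1j0p,\qquad\gamma_c=\mat10c1,\qquad w=\mat0{-1}{p^r}0,$$
$$UF=p^{-1/2}\sum_{j\bmod p}F|\beta_j,\qquad WF=F|w,\qquad (VF)(z)=F(pz).$$
Then $U$ is the usual operator $U_p$, the operator $W$ maps $M_\psi$ to $M_{\psi^{-1}}$, and $W^2=\psi(-1)Z^r$. Note also that $F|\mat p001=p^{1/2}VZF$.

Let $\Lambda=\Z_p[[\Z_p^\times]]$. We let the group element $[d]\in\Lambda$ act by $d^{k-1}\psi(d)$ on forms of weight $k$ and character $\psi$ at $p$. Consider the ring
$$\HH=\Lambda[(\Z/N\Z)^\times][\,T_\ell\ (\ell\neq p),\ U^{\pm1}],$$
with independent variables $T_\ell$ and $U$. Define $T_n\in\HH$ by the usual recursions, so that $T_p=U$, $T_{\ell^j}=T_\ell^j$ for $\ell\mid Np$, and $T_{\ell^{j+1}}=T_\ell T_{\ell^j}-[\ell]\langle\ell\rangle T_{\ell^{j-1}}$ otherwise.

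\begin{definition}
The \emph{companion involution} $\iota$ of $\HH$ is given by
$$\iota[d]=[d]^{-1},\qquad\iota\langle d\rangle=\langle d\rangle,\qquad\iota T_\ell=[\ell]^{-1}T_\ell,\qquad\iota U=ZU^{-1}.$$
\end{definition}

One has $\iota T_n=[n]^{-1}T_n$ whenever $p\nmid n$.

\subsection{The companion operator}
For holomorphic newforms the next two lemmas are familiar from the work of Atkin and Li \cite{AL}. We need them for all meromorphic forms.

\begin{lemma}\label{invertible}
The operator $U$ is bijective on $M_\psi$, and $UW=WZU^{-1}$.
\end{lemma}

\begin{proof}
With $c=-jp^{r-1}$ one has
$$w\beta_jw^{-1}\beta_i=p\mat{1-ic}{i}{-ic^2}{1+ic}\gamma_c ,$$
and $p^r\mid c^2$ because $r\geq2$. Hence
$$UW^{-1}UWF=\frac1p\sum_{j\bmod p}\Big(\sum_{i\bmod p}\psi(1-ijp^{r-1})\Big)ZF|\gamma_{-jp^{r-1}}=ZF,$$
since $\psi$ is primitive. So $U$ is surjective on $M_\psi$ and injective on $M_{\psi^{-1}}$. Now exchange $\psi$ and $\psi^{-1}$.
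\end{proof}

Thus $M_\psi$ is an $\HH$-module. Put $\varepsilon_\psi=p^{-r/2}\sum_{u\bmod p^r}\psi(u)e^{-2\pi iu/p^r}$. As $r\geq2$ this is a root of unity \cite[\S12.3]{IK}, and $\varepsilon_\psi\varepsilon_{\psi^{-1}}=\psi(-1)$. Define
$$C=\varepsilon_\psi^{-1}Z^{-r}WU^r:M_\psi\to M_{\psi^{-1}}.$$

\begin{lemma}\label{companion}
One has $a_n(CF)=\psi(n)^{-1}a_n(F)$ for $p\nmid n$. Moreover $C^2=1$ and $TC=C\,\iota(T)$ for all $T\in\HH$.
\end{lemma}

\begin{proof}
We have $WU^rF=p^{-r/2}\sum_{j\bmod p^r}F|\mat1j0{p^r}w$. Since $\beta_0w=w\mat p001$, the terms with $p\mid j$ add up to $VZWU^{r-1}F$, which is a series in $q^p$. For $p\nmid j$ one has
$$\mat1j0{p^r}w=p^r\mat j0{p^r}{1/j}\mat1{-1/(jp^r)}01.$$
So these terms contribute $\varepsilon_\psi\psi(n)^{-1}a_n(Z^rF)$ to the $n$-th coefficient. This proves the first claim.

Lemma \ref{invertible} gives $(WU^r)^2=W^2Z^r=\psi(-1)Z^{2r}$, whence $C^2=1$. It also gives the last claim for $T=U$, and that claim is clear for $[d]$ and $\langle d\rangle$. Let $D=T_\ell C-C[\ell]^{-1}T_\ell$. The first claim shows that $a_n(DF)=0$ for all $F$ and all $p\nmid n$. As $UD=DZU^{-1}$, the same holds for all $n\neq0$. A form of weight one with constant expansion is zero, so $D=0$.
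\end{proof}

\subsection{Valuations at the cusps}
For $0\leq a\leq r$ put $m_a=\max(r/2-a,0)$ and
$$v_a(F)=m_a+\min\{v(F|\gamma_c):\val_p(c)=a\},\qquad F\in M_\psi.$$
Thus $v_r=v$. The number $p^{m_a}$ is the square root of the width of the cusp $\gamma_c\infty$ of $\Gamma_0(p^r)$.

\begin{prop}\label{valuations}
Let $F\in M_\psi$. Then
\begin{enumerate}
\item $v_a(WF)=v_{r-a}(F)$ for $0\leq a\leq r$;
\item $v_a(UF)\geq v_{\min(a+1,r)}(F)$ for $1\leq a\leq r$;
\item $v(WUF-VZWF)\geq v_1(F)$, and hence $v_0(UF)\geq\min(v_0(F),v_1(F))$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from \eqref{borel}, the identity $w\gamma_c=\gamma_{-p^r/c}\mat{-c}{-1}0{-p^r/c}$, and the equality $m_a+a-r/2=m_{r-a}$.

In $WUF=p^{-1/2}\sum_jF|\beta_jw$ the term $j=0$ is $VZWF$. For the others $\beta_jw=\gamma_{p/j}\mat{jp^r}{-1}0{p/j}$, so by \eqref{borel} they have valuation $v(F|\gamma_{p/j})+r/2-1\geq v_1(F)$. This proves (3).

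Part (2) is clear for $a=r$. Let $1\leq a<r$ and $\val_p(c)=a$. Suppose first that $2a+2\leq r$, so that $m_a-m_{a+1}=1$. With $u=1+jc$ we have $\beta_j\gamma_c=\gamma_{pc/u}\mat uj0{p/u}$. So the $j$-th term of $UF|\gamma_c$ has valuation $v(F|\gamma_{pc/u})-1$, which suffices.

Suppose now that $2a+1\geq r$. Then
$$\beta_j\gamma_c=\mat{1+jc+j^2c^2}{-j^2c/p}{pjc^2}{1-jc}\gamma_{pc}\beta_j,$$
and the first factor lies in $K_0$. Writing $F|\gamma_{pc}=\sum b_\nu q^\nu$ we get
$$UF|\gamma_c=\sum_\nu b_\nu\Big(\frac1p\sum_{j=0}^{p-1}\phi_\nu(j)\Big)q^{\nu/p},\qquad\phi_\nu(j)=\psi(1-jc)e^{2\pi i\nu j/p}.$$
Since $F|\beta_j$ depends only on $j$ modulo $p$, so does $\phi_\nu(j)$ whenever $b_\nu\neq0$. Since $p^r\mid c^3$, we also have
$$\phi_\nu(j+j')=\phi_\nu(j)\phi_\nu(j')\psi(1-jj'c^2).$$
If $2a\geq r$, then $\phi_\nu$ is a character, its sum is $0$ or $p$, and $m_a=m_{a+1}$. If $2a=r-1$, then $\phi_\nu(j)=\zeta^{j^2+tj}$ for some $t$ and some primitive $p$-th root of unity $\zeta$. Its sum is a quadratic Gauss sum, of valuation $1/2$, and $m_a-m_{a+1}=1/2$. In both cases (2) follows.
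\end{proof}

\section{Weight one forms with torsion coefficients}

\subsection{$p$-adic modular forms}\label{padic}
Let $\Psi$ be a finite set of wild characters of conductor dividing $p^r$, and let $\Lambda_\Psi$ be the image of $\Lambda\otimes\Oo$ in $\prod_{\psi\in\Psi}\Oo$. Let $I_0$ be the ordinary locus, cusps included, of the formal completion of $X_1(N)_\Oo$. Let $I_r\to I_0$ be the Igusa cover, which is \'etale with group $\Delta=(\Z/p^r\Z)^\times$. Write $A$ for the semi-local ring of $X_1(N)_\Oo$ at the supersingular points of its special fibre, and $\fj$ for the Jacobson radical of $A$.

Consider the generic stalk of $\omega\otimes E/\Oo$ on $I_r$, where $\omega$ is the sheaf of weight one forms. Let $\mA_\Psi$ be its largest submodule on which $\Lambda\otimes\Oo$ acts through $\Lambda_\Psi$. Let $\mB_\Psi\subset\mA_\Psi$ consist of the sections that are regular on $I_r$ and vanish at the cusps. These are Katz's $p$-adic cusp forms with coefficients in $E/\Oo$. Elements of $\mA_\Psi$ are determined by their $q$-expansions. The operators $T_n$ and $V$ act on both modules, and $\mA_\Psi$ is an $A$-module.

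We say that a vector is \emph{periodic} if it is fixed by a positive power of $U$. We need three standard facts.

(a) One has $\mA_\Psi=\sum_{\psi\in\Psi}\mA_\psi$ and $\mB_\Psi=\sum_{\psi\in\Psi}\mB_\psi$. Indeed, $I_0$ is affine and the cover is \'etale. So the generic stalk and the module of regular cuspidal sections are divisible and are direct summands of induced $\Delta$-modules. They are therefore injective over $\Oo[\Delta]$, and we apply this to the inclusion $\Lambda_\Psi\subset\prod_\psi\Oo$.

(b) Suppose that all $\psi\in\Psi$ have the same reduction $\ov\psi$. The submodule of $\mA_\Psi$ killed by the maximal ideal of $\Lambda_\Psi$ is then the space of rational functions on the Igusa curve of level $p$ over $\F$ on which $\F_p^\times$ acts by $d\mapsto d\,\ov\psi(d)$. On it $V$ is pullback by Frobenius. This curve is totally ramified over the supersingular points of $X_1(N)_\F$ \cite[Chapter 12]{KM}.

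(c) Let $\T=\HH/\fI$ be the ordinary cuspidal Hecke algebra of tame level $N$. By Hida's theorems (\cite[\S\S1--3]{Hida}, \cite[\S3.2]{GME}) it is finite and free over $\Z_p[[1+p\Z_p]]$, and the map $f\mapsto L_f$ given by $L_f(T)=a_1(Tf)$ identifies the periodic vectors of $\mB_\Psi$ with $\Hom_\Oo(\T\otimes_\Lambda\Lambda_\Psi,E/\Oo)$.

\subsection{A single character}\label{single}
Let $\psi$ be wild of conductor $p^r$. Let $\mX$ be the normalisation of $X_1(N)_\Oo$ in the modular curve of level $\Gamma_1(N)\cap\Gamma_0(p^r)$ over $E$. The space $M_\psi$ has dimension one over its function field. Each component of the special fibre corresponds to a valuation $F\mapsto v(F|\gamma_c)$ with $a=\val_p(c)\in\{0,\dots,r\}$, and we call $a$ its \emph{type}. At an ordinary point of such a component the connected part of the cyclic subgroup has order $p^a$. So components of different types meet only at supersingular points.

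\begin{definition}
The sections of $\mL_\psi$ over a non-empty open set $\mathcal U\subset\mX$ are the $F\in M_\psi$ which are holomorphic and vanish at the cusps over $\mathcal U_E$, and which satisfy $v(F|\gamma_c)+m_a\geq0$ for each component of the special fibre meeting $\mathcal U$.
\end{definition}

This is a reflexive coherent sheaf of rank one, and $H^0(\mX,\mL_\psi)$ is a lattice in the space of classical cusp forms of weight one, level $Np^r$ and character $\psi$ at $p$.

\begin{rem}
If $r=2m$, then by \eqref{borel} the conditions $v_a(F)\geq0$ for all $a$ say that $F(z/p^m)$ has integral expansion at every cusp of $\Gamma_1(N)\cap\Gamma(p^m)$. So in this case our integral structure is the usual one of $\omega$ at full level $p^m$.
\end{rem}

Let $M_\psi^{\rm ss}\subset M_\psi$ consist of the forms that are holomorphic at all points with supersingular reduction. Let $M_\psi^{\rm ord}$ consist of those that are holomorphic at all other points and vanish at the cusps. Isogenies preserve the type of reduction, so these conditions are preserved by $W$ and by the Hecke operators. By Lemma \ref{invertible} they are also preserved by $U^{-1}$.

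Let $M_\psi^+=\{F:v_a(F)\geq0\text{ for all }a\}$. By weak approximation
$$\mK:=M_\psi/M_\psi^+=\mK_0\oplus\dots\oplus\mK_r,$$
where $\mK_a$ is the sum of the stalks of $\mL_\psi\otimes E/\Oo$ at the generic points of type $a$. As $\mL_\psi$ is reflexive, $\mL_\psi/\varpi^n$ has no embedded points. So sections of $\mL_\psi\otimes E/\Oo$ are determined by their generic germs.

The sections over the semi-local scheme at the supersingular points form the image of $M_\psi^{\rm ss}$ in $\mK$. The sections over the ordinary locus form a submodule $\mQ=\mQ_0\oplus\dots\oplus\mQ_r$. This is the image of $M_\psi^{\rm ord}$, because the non-vanishing locus of $E_{p-1}$ in $\mX$ is affine. The ordinary locus of type $r$ is $I_0$, so $\mK_r=\mA_\psi$ and $\mQ_r=\mB_\psi$.

Write $\{F\}\in\mA_\psi$ for the class of $F$, that is, its $q$-expansion modulo $\Oo$. Define
$$\sigma:M_\psi\to\mA_\psi\oplus\mA_{\psi^{-1}},\qquad\sigma(F)=(\{F\},\{UCF\}).$$

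\begin{prop}\label{twocusps}
The map $\sigma$ is surjective with kernel $M_\psi^+$, and $\sigma(M_\psi^{\rm ord})=\mB_\psi\oplus\mB_{\psi^{-1}}$. It induces an isomorphism
$$H^0(\mX,\mL_\psi\otimes E/\Oo)\cong\sigma(M_\psi^{\rm ord})\cap\sigma(M_\psi^{\rm ss}).$$
\end{prop}

\begin{proof}
By Proposition \ref{valuations} and Lemma \ref{invertible}, $U$ is an automorphism of $\mK$ and of $\mQ$. Write $\mK_{\leq a}$ and $\mK_{\geq a}$ for the partial sums. Parts (2) and (3) of that proposition give
$$U\mK_{\leq a}\subset\mK_{\leq a-1}\quad(1\leq a<r),\qquad U\mK_{\geq a}\subset\mK_{\geq a-1}\quad(1\leq a\leq r).$$
Conjugating the second inclusion for $\psi^{-1}$ by $W$ gives $U^{-1}\mK_{\leq a}\subset\mK_{\leq a+1}$. Hence $U^{r-1}$ maps $\mK_{\leq r-1}$ isomorphically onto $\mK_0$, and $\mQ_{\leq r-1}$ onto $\mQ_0$.

Now $\mK_{\leq r-1}$ is the kernel of the first coordinate of $\sigma$, and $UC=\varepsilon_\psi^{-1}Z^{1-r}WU^{r-1}$. Since $W$ identifies $\mK_0$ with $\mA_{\psi^{-1}}$ and $\mQ_0$ with $\mB_{\psi^{-1}}$, the first sentence follows. The second follows from the description of sections given above.
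\end{proof}

\subsection{Several characters}
Proposition \ref{twocusps} describes $H^0(\mX,\mL_\psi\otimes E/\Oo)$ by two $q$-expansions, and we use this description to allow congruences between different characters. For a finite set $\Psi$ of wild characters put $M_\Psi=\bigoplus_{\psi\in\Psi}M_\psi$, and define $M_\Psi^{\rm ord}$, $M_\Psi^{\rm ss}$ and $C$ componentwise. Adding the maps $\sigma$ gives
$$\sigma:M_\Psi\to\mA_\Psi\oplus\mA_{\Psi^{-1}}.$$
By (a) this map is surjective and $\sigma(M_\Psi^{\rm ord})=\mB_\Psi\oplus\mB_{\Psi^{-1}}$. Its kernel $M_\Psi^+$ consists of the forms $F$ such that $F$ and $UCF$ have integral $q$-expansions.

\begin{definition}
The module of \emph{weight one cusp forms with characters in $\Psi$ and coefficients in $E/\Oo$} is
$$S_\Psi=\sigma(M_\Psi^{\rm ord})\cap\sigma(M_\Psi^{\rm ss}).$$
The $q$-expansion of an element is that of its first coordinate. We write $S_\infty$ for the union of the $S_\Psi$ as $\Psi$ and $E$ grow.
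\end{definition}

Thus $S_\psi=H^0(\mX,\mL_\psi\otimes E/\Oo)$. For larger $\Psi$ we do not claim that $S_\Psi$ is the cohomology of a coherent sheaf.

Put $\theta F=\sum_{p\nmid n}a_n([n]^{-1}F)q^n$. Lemma \ref{companion} gives $CF=\theta F+VUCF$ and $UCU=ZC$. So if $\sigma(F)=(f,g)$, then
\begin{equation}\label{Uaction}
\sigma(UF)=(Uf,\ \theta Zf+VZg),\qquad\sigma(UCF)=(g,Zf).
\end{equation}
The operators $[d]$, $\langle d\rangle$ and $T_n$ preserve integrality of $q$-expansions. Therefore $U$ preserves $M_\Psi^+$, and $UC$ maps it isomorphically onto $M_{\Psi^{-1}}^+$. Since $UC$ intertwines $T$ with $\iota(T)$, it follows that all of $\HH$ preserves $M_\Psi^+$. Hence $\HH$ acts on $\mA_\Psi\oplus\mA_{\Psi^{-1}}$ and on $S_\Psi$, with $U$ acting by \eqref{Uaction}.

\section{The control theorem}

\subsection{Polar parts at the supersingular points}
Let $\Psi$ be a finite set of wild characters of conductor dividing $p^r$, and put $\mR=\sigma(M_\Psi^{\rm ss})$.

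\begin{lemma}\label{R}
\begin{enumerate}
\item The projection $\mR\to\mA_\Psi$ is surjective.
\item For each $n$, the projections of $\mR[\varpi^n]$ to $\mA_\Psi$ and to $\mA_{\Psi^{-1}}$ are contained in finitely generated $A$-modules.
\item For each $x\in\mA_{\Psi^{-1}}$ there is an $e$ such that $(0,V^r(\phi x))\in\mR$ for all $\phi\in\fj^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a single $\psi$, the module $M_\psi^{\rm ss}\cap M_\psi^+$ is the stalk of $\mL_\psi$ at the set of supersingular points, so it is finitely generated over $A$. The module $P_\psi=M_\psi/(M_\psi^{\rm ss}+M_\psi^+)$ of polar parts is supported at those points.

(1) By (a) we may assume $\Psi=\{\psi\}$. Let $\xi$ be the quotient of the discriminant form by its image under $V$. It is a modular function for $\Gamma_0(p)$ with no zeros or poles outside the cusps. It has valuation $0$ on the components of type $a\geq1$ and valuation $12$ on the component of type $0$. On the curve of level $\Gamma_1(N)\cap\Gamma_0(p)$ the latter passes through every supersingular point. So $\xi$ is regular and vanishes at all supersingular points of $\mX$, and each element of $P_\psi$ is killed by a power of $\xi$. On the other hand $\xi$ acts bijectively on $M_\psi^{\rm ss}$ and on $\mA_\psi$. The cokernel of $M_\psi^{\rm ss}\to\mA_\psi$ is a quotient of $P_\psi$, and so it vanishes.

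(2) Let $F=\sum F_\psi\in M_\Psi^{\rm ss}$ with $\varpi^nF\in M_\Psi^+$. The module $M_\Psi^+$ is stable under the $[d]$, so $p^r\varpi^nF_\psi$ lies in $M_\psi^{\rm ss}\cap M_\psi^+$ for each $\psi$. The same holds for $UCF_\psi$ with $\psi^{-1}$ in place of $\psi$. The claim follows because $F\mapsto\{F\}$ is $A$-linear.

(3) By (a) we may assume $\Psi=\{\psi\}$, of conductor $p^s$ with $s\leq r$. Regard $\phi x$ as an element of $M_{\psi^{-1}}/M_{\psi^{-1}}^+$ supported on the component of type $s$. If $e$ is large, its polar part vanishes. So $W^{-1}(\phi x)\in\mK_0$ is the class of some $F\in M_\psi^{\rm ss}$. By Proposition \ref{valuations}, $U$ preserves $\mK_0$ and $WU=VZW$ there. Hence
$$\sigma(F)=(0,\ \varepsilon_\psi^{-1}V^{s-1}(\phi x)).$$
Finally $\mR$ is stable under $Z^{-1}U$, which maps $(0,y)$ to $(0,Vy)$.
\end{proof}

\begin{prop}\label{noperiodic}
The module $(\mA_\Psi\oplus\mA_{\Psi^{-1}})/\mR$ has no non-zero periodic vector.
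\end{prop}

\begin{proof}
Decomposing under the $(p-1)$-st roots of unity in $\Z_p^\times$, we may assume that all $\psi\in\Psi$ have the same reduction $\ov\psi$. The operator $UC$ identifies the modules for $\Psi$ and $\Psi^{-1}$ and preserves periodicity. Since $p\geq5$, the characters $d\,\ov\psi(d)$ and $d\,\ov\psi(d)^{-1}$ of $\F_p^\times$ are not both trivial. So we may assume that the second is non-trivial.

Choose a chain of ideals $\Lambda_{\Psi^{-1}}=J_0\supset J_1\supset\cdots$ with quotients $\F$, cofinal with the powers of $\varpi$. Suppose that we are given a non-zero periodic class. By Lemma \ref{R}(1) it has a representative $(0,x)$. Choose one with $J_ix=0$ for the smallest possible $i$. Then $i\geq1$. Pick $t\in J_{i-1}\smallsetminus J_i$ and put $\ov x=tx$. This element is non-zero and is killed by the maximal ideal. By (b) it is a rational function on the Igusa curve transforming by a non-trivial character of $\F_p^\times$.

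Let $m$ be any positive integer such that $Z^m=1$ and $U^m$ fixes our class. By \eqref{Uaction}, $(0,V^mx)$ represents the same class, so $(0,V^mx-x)\in\mR$. By Lemma \ref{R}(2), the poles of $V^m\ov x-\ov x$ at the supersingular points have order bounded independently of $m$. But $V$ permutes these points and multiplies orders by $p$. Hence $\ov x$ is regular at all of them. Each of them is fixed by $\F_p^\times$, so $\ov x$ in fact vanishes there.

It follows that $V^{m-r}\ov x/\ov x$ is a function on $X_1(N)_\F$ whose order at every supersingular point tends to infinity with $m$. For large $m$ it is the reduction of some $\phi\in\fj^e$, with $e$ as in Lemma \ref{R}(3). Put
$$x'=V^mx-V^r(\phi x).$$
Then $(0,x')$ represents our class. It is killed by $J_i$ and by $t$, and therefore by $J_{i-1}$. This contradicts the choice of $i$.
\end{proof}

\begin{cor}\label{periodic}
The module $S_\Psi$ is the set of periodic vectors in $\mB_\Psi\oplus\mB_{\Psi^{-1}}$.
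\end{cor}

\begin{proof}
A periodic vector lies in $\mR$ by Proposition \ref{noperiodic}. Conversely, the coordinates of the elements of $S_\Psi[\varpi^n]$ are regular on the ordinary locus and, by Lemma \ref{R}(2), have bounded poles at the supersingular points. They are thus global sections of a fixed coherent sheaf on $X_1(N)_{\Oo/\varpi^n}$. So $S_\Psi[\varpi^n]$ is finite, and $U$ permutes it.
\end{proof}

\subsection{The main result}
Recall that our only assumptions are $p\geq5$, $N\geq5$ and $p\nmid N$. Put
$$\Tone=\HH/(\fI+\iota\fI).$$
This is a quotient of $\T$, so it is finite over $\Lambda$.

\begin{thm}\label{control}
For every finite set $\Psi$ of wild characters, the pairing $(T,s)\mapsto a_1(Ts)$ gives an isomorphism of $\HH$-modules
$$S_\Psi\cong\Hom_\Oo(\Tone\otimes_\Lambda\Lambda_\Psi,E/\Oo).$$
The image of $\HH$ in the endomorphism ring of $S_\infty$ is $\Tone$.
\end{thm}

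\begin{proof}
Let $s=(f,g)\in S_\Psi$. Both $s$ and $UCs=(g,Zf)$ are periodic, so $f$ and $g$ are periodic. On periodic vectors $U^{-1}$ acts as a positive power of $U$, so the first projection is $\HH$-linear there. Since $a_1(CF)=a_1(F)$, Lemma \ref{companion} gives
$$L_f(T)=a_1(Ts),\qquad L_g(T)=a_1(TUCs)=L_f(\iota(TU)).$$
By (c), both $L_f$ and $L_g$ kill $\fI$. Hence $L_f$ kills $\fI+\iota\fI$, and it determines $f$ and $g$. So the map in the theorem is well defined and injective.

Conversely, let $L$ belong to the right-hand side. By (c) there are periodic $f_L\in\mB_\Psi$ and $g_L\in\mB_{\Psi^{-1}}$ with functionals $L$ and $T\mapsto L(\iota(TU))$. We claim that
\begin{equation}\label{equivariant}
U(f_L,g_L)=(f_{UL},g_{UL}).
\end{equation}
This is clear for the first coordinate. For the second we have
$$a_n(g_{UL})=L(U\iota(T_nU))=L(Z\iota(T_n)).$$
If $p\nmid n$, this equals $L([n]^{-1}ZT_n)=a_n(\theta Zf_L)$. If $n=pn'$, it equals $L(\iota(ZT_{n'}U))=a_{n'}(Zg_L)$. Comparing with \eqref{Uaction} proves \eqref{equivariant}. The functional $L$ factors through a finite ring, so it is periodic. Hence $(f_L,g_L)$ is periodic, and it lies in $S_\Psi$ by Corollary \ref{periodic}. This proves surjectivity.

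Finally, take for $\Psi$ the set of all wild characters of conductor dividing $p^r$. Then $\Lambda_\Psi=(\Lambda/\nu_r)\otimes\Oo$ with $\nu_r=([1+p]^{p^{r-1}}-1)/([1+p]-1)$. So the annihilator of $S_\Psi$ in $\Tone$ is $\nu_r\Tone$. As $\nu_r\to0$, these ideals have zero intersection.
\end{proof}

\subsection{Growth of torsion and Greenberg's conjecture}
Fix a character $\ov\psi:\Z_p^\times\to\F_p^\times$. Let $\Tone_{\ov\psi}$ be the corresponding component of $\Tone$. It is a finite module over $\Z_p[[1+p\Z_p]]$.

\begin{cor}\label{growth}
Let $\psi$ run over the wild characters lifting $\ov\psi$, and let $p^r$ be the conductor of $\psi$.
\begin{enumerate}
\item The dimension of $H^0(\mX,\mL_\psi/\varpi)$ over $\F$ does not depend on $\psi$.
\item There are integers $\mu,\lambda\geq0$ such that for all large $r$
$$\val_p\Fitt_\Oo\big(H^1(\mX,\mL_\psi)_{\rm tors}\big)=\mu+\frac{\lambda}{p^{r-2}(p-1)}.$$
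Moreover $\lambda$ is at least the $\Z_p$-rank of the submodule of $\Tone_{\ov\psi}$ consisting of the $\Z_p[[1+p\Z_p]]$-torsion elements.
\end{enumerate}
\end{cor}

\begin{proof}
The space in (1) is $S_\psi[\varpi]$, which is dual to $\Tone\otimes_{\Lambda,\ov\psi}\F$.

The quotient of $S_\psi$ by its divisible part $H^0(\mX,\mL_\psi)\otimes E/\Oo$ is $H^1(\mX,\mL_\psi)_{\rm tors}$. So this group is dual to the torsion submodule of $\Tone\otimes_{\Lambda,\psi}\Oo$. Let $h$ be the rank of $\Tone_{\ov\psi}$, and let $P_1,\dots,P_s$ be non-zero generators of its $h$-th Fitting ideal. By Weierstrass preparation,
$$\val_p\psi(P_i)=\mu(P_i)+\frac{\lambda(P_i)}{p^{r-2}(p-1)}$$
for large $r$. Fitting ideals commute with base change. So for such $r$ the module $\Tone\otimes_{\Lambda,\psi}\Oo$ has rank $h$, and the $\psi(P_i)$ generate the Fitting ideal of its torsion. We take for $(\mu,\lambda)$ the lexicographically smallest pair $(\mu(P_i),\lambda(P_i))$. Localising at primes of height one shows that each $P_i$ is divisible by the characteristic power series of the torsion submodule of $\Tone_{\ov\psi}$. This gives the last claim.
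\end{proof}

\begin{cor}\label{greenberg}
Let $f$ be a $p$-ordinary newform of level $N$ and weight $k\geq2$, with ordinary $p$-stabilisation $f_\alpha$. Then $\rho_f|_{D_p}$ is split if and only if, for every $n$, the series $p^{-n}f_\alpha$ modulo $\ov\Z_p$ is the $q$-expansion of an element of $S_\infty$.

The number of such split $f$ without complex multiplication, over all weights $k\geq2$ with $d^{k-1}=\ov\psi(d)$ on $\F_p^\times$, is at most $\lambda$.
\end{cor}

\begin{proof}
Let $x:\T\to\ov\Z_p$ be the system of eigenvalues of $f_\alpha$. Modulo $p^n$ it kills $\nu_r$ for large $r$. So by Theorem \ref{control} the stated condition says that $x$ factors through $\Tone$, or equivalently that $x\circ\iota$ factors through $\T$.

Let $f_\beta$ be the other $p$-stabilisation. Breuil and Emerton \cite[Th\'eor\`eme 1.1.3]{BE} prove that $\rho_f|_{D_p}$ is split if and only if $f_\beta=(q\,d/dq)^{k-1}g$ for an overconvergent form $g$ of weight $2-k$. Such a $g$, adjusted by a constant if $k=2$, is an eigenform with eigenvalues $x\circ\iota$. It is ordinary, and it is cuspidal because these eigenvalues are not Eisenstein. Conversely, the normalised ordinary $p$-adic eigenform with these eigenvalues is overconvergent and satisfies the same equation. This proves the first claim.

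Consider an irreducible component of $\operatorname{Spec}\Tone_{\ov\psi}$ that dominates weight space. By Theorem \ref{control}, its points above the wild characters are classical eigenforms of weight one. Their Galois representations have finite image \cite{DS}, and inertia at $p$ acts by $\psi\oplus1$. For $r\geq3$ the projective image thus has an element of order greater than $5$, so it is dihedral. Infinitely many of these forms are induced from the same quadratic field, because that field is unramified outside $Np$. Hence $T_\ell$ vanishes on the whole component for every inert $\ell\nmid Np$.

A split form without complex multiplication lies on no such component. So it is an isolated point of $\operatorname{Spec}\Tone_{\ov\psi}[1/p]$. The number of these points over $\ov\Q_p$ is at most the $\Z_p$-rank of the torsion submodule, which is at most $\lambda$.
\end{proof}

\section{$R=T$ theorem in the split case}\label{RTsection}

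\subsection{Assumptions}
Let $p\geq7$, let $\Sigma$ be a finite set of primes containing $p$, and let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$ and $\infty$. Let $\mathbf k$ be a finite field of characteristic $p$ and $\rho_0:G_\Sigma\to\GL_2(\mathbf k)$ a continuous odd representation. We assume:
\begin{enumerate}
\item $\rho_0$ is absolutely irreducible on $G_{\Q(\zeta_p)}$;
\item $\rho_0|_{D_p}=\ov\chi_1\oplus\ov\chi_2$ with $\ov\chi_2$ unramified and $\ov\chi_1\neq\ov\chi_2$.
\end{enumerate}
We take
$$N=N(\rho_0)\prod_{\ell\in\Sigma,\ \ell\neq p}\ell^{\dim\rho_0^{I_\ell}},$$
where $N(\rho_0)$ is the prime-to-$p$ conductor. We suppose that $N\geq5$, which can be arranged by enlarging $\Sigma$. In this section we extend scalars in $\Lambda$, $\HH$, $\T$ and $\Tone$ to the Witt vectors $\Oo_0$ of $\mathbf k$, and we take $\Oo\supset\Oo_0$.

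\subsection{The deformation problems}
A deformation $\rho$ of $\rho_0$ is \emph{ordinary} if $\rho|_{D_p}$ has an unramified free quotient $\chi_2$ of rank one lifting $\ov\chi_2$. It is \emph{split} if in addition $\rho|_{D_p}\cong\chi_1\oplus\chi_2$. We impose no condition on the determinant. Let $R^{\rm ord}$ and its quotient $R^{\rm split}$ be the universal rings.

For any deformation write $\det\rho=\kappa\chi$, with $\kappa$ unramified outside $p$ and $\chi$ unramified at $p$. We regard $\kappa$ as a character of $\Z_p^\times$ and put $\rho^\iota=\rho\otimes\kappa^{-1}$. The representation $\rho_0^\iota$ satisfies (1) and (2), with unramified character $\ov\chi_1\ov\kappa^{-1}$ and with the same $N$.

We use the following theorem of Wiles \cite[Theorem 3.3]{Wiles}, Taylor--Wiles \cite{TW} and Diamond \cite{Dia}; see \cite[\S2.4]{EPW} for the choice of level. Its hypothesis that $\rho_0$ comes from an ordinary form with the prescribed $\ov\chi_2$ is supplied by \cite{KW}, \cite{Gross} and \cite{CV}.

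\begin{thm}\label{Wiles}
There are a maximal ideal $\fm$ of $\T$ and an isomorphism $\T_\fm\cong R^{\rm ord}$ under which
$$T_\ell\mapsto\tr\rho(\Frob_\ell)\ \ (\ell\notin\Sigma),\qquad T_\ell\mapsto0\ \ (\ell\mid N),\qquad U\mapsto\chi_2(\Frob_p),$$
$$[d]\mapsto\kappa(d),\qquad\langle d\rangle\mapsto\chi(d).$$
\end{thm}

\subsection{Modularity of split deformations}

\begin{thm}\label{RT}
The isomorphism of Theorem \ref{Wiles} induces $R^{\rm split}\cong\Tone_\fm$. Thus $R^{\rm split}$ is the Hecke algebra of $(S_\infty)_\fm$, and for every wild $\psi$
$$H^0(\mX,\mL_\psi\otimes E/\Oo)_\fm\cong\Hom_\Oo(R^{\rm split}\otimes_{\Lambda,\psi}\Oo,E/\Oo).$$
\end{thm}

\begin{proof}
Let $\rho$ be the universal split deformation and $x:\HH\to R^{\rm split}$ the associated homomorphism. The twist $\rho^\iota$ is an ordinary deformation of $\rho_0^\iota$. It has determinant $\kappa^{-1}\chi$ and unramified quotient $\chi_1\kappa^{-1}=\chi\chi_2^{-1}$. So the homomorphism which Theorem \ref{Wiles} attaches to it is $x\circ\iota$. Hence $x$ kills $\iota\fI$, and $R^{\rm split}$ is a quotient of $\Tone_\fm$.

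In particular $\Tone_\fm\neq0$. It carries an ordinary deformation $\rho$ of $\rho_0$ and, through $\iota$, an ordinary deformation $\rho'$ of $\rho_0^\iota$. The representations $\rho'$ and $\rho^\iota$ have the same traces and are residually absolutely irreducible, so they are isomorphic. Therefore $\rho|_{D_p}$ has a free quotient of rank one lifting $\ov\chi_1$, as well as one lifting $\ov\chi_2$. Since $\ov\chi_1\neq\ov\chi_2$, Nakayama's lemma shows that it maps isomorphically onto their sum. So $\Tone_\fm$ is a quotient of $R^{\rm split}$, and the two quotients of $\T_\fm$ agree. The rest follows from Theorem \ref{control}.
\end{proof}

Suppose from now on that
\begin{enumerate}\setcounter{enumi}{2}
\item $\ov\chi_1\ov\chi_2^{-1}$ is not the mod $p$ cyclotomic character;
\item the projective image of $\rho_0$ is not dihedral.
\end{enumerate}
Assumption (3) is harmless, as it holds for at least one of $\rho_0$ and $\rho_0^\iota$.

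By (2) and (3), the groups $H^0$ and $H^2$ of $D_p$ with coefficients in $\ov\chi_1\ov\chi_2^{-1}$ vanish. So $H^1(D_p,\T_\fm(\chi_1\chi_2^{-1}))$ is free of rank one over $\T_\fm$, and its formation commutes with base change. Choose a basis, and let $b\in\T_\fm$ be the coordinate of the class of the extension $\rho|_{D_p}$. Put $\Lambda_0=\Oo_0[[1+p\Z_p]]$ and
$$\mZ=\det{}_{\Lambda_0}(b\mid\T_\fm)\in\Lambda_0 .$$

\begin{thm}\label{order}
Assume (1)--(4).
\begin{itemize}
\item[(i)] For every wild $\psi$ lifting $\ov\kappa$, the group $H^0(\mX,\mL_\psi\otimes E/\Oo)_\fm$ is finite and non-zero, of order $\#\Oo/\psi(\mZ)$.
\item[(ii)] The ring $R^{\rm split}$ is Cohen--Macaulay of dimension one. It is a torsion $\Lambda_0$-module with characteristic ideal $(\mZ)$.
\item[(iii)] The invariant $\lambda(\mZ)$ is the dimension of $R^{\rm split}[1/p]$ over $\Oo_0[1/p]$. The invariant $\mu(\mZ)$ is positive if and only if $\rho_0$ has a split deformation with non-constant trace to $\mathbf k'[[t]]$ for some finite extension $\mathbf k'$ of $\mathbf k$. At least one of the two is positive.
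\end{itemize}
\end{thm}

\begin{proof}
By the base change property $R^{\rm split}=\T_\fm/(b)$, and $b$ is not a unit by (2). So by Theorem \ref{RT} the group in (i) is dual to the cokernel of $b$ on the non-zero finite free $\Oo$-module $\T_\fm\otimes_{\Lambda_0,\psi}\Oo$.

If the group were infinite, it would have a non-zero divisible part. There would then be a classical eigenform of weight one lifting $\rho_0$, with inertia at $p$ acting by $\psi\oplus1$. Its projective image would be finite with an element of order $p\geq7$, hence dihedral. This contradicts (1) and (4), and (i) follows.

In particular $\mZ\neq0$. So $b$ is a non-zero-divisor in the finite free $\Lambda_0$-algebra $\T_\fm$, which gives (ii) and the statement about $\lambda(\mZ)$. The invariant $\mu(\mZ)$ is positive exactly when $R^{\rm split}/p$ has dimension one. In that case the normalisation of one of its components is a ring $\mathbf k'[[t]]$. As $R^{\rm split}$ is generated by traces, this gives the stated criterion. Finally, $\mZ$ is not a unit.
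\end{proof}

\subsection{Examples}
We first show that Theorem \ref{order} applies for every $p\geq7$. Take an elliptic curve over $\F_p$ whose Frobenius has trace $2$. The $p$-torsion of its canonical lift is split over $\Q_p$, and so is that of every sufficiently close curve. By Hilbert irreducibility with weak approximation, there is such a curve over $\Q$ whose mod $p$ representation $\rho_0$ has image $\GL_2(\F_p)$. Assumptions (1)--(4) hold. So for every $r\geq2$ there is a mod $p$ eigenform of weight one and level $Np^r$ with representation $\rho_0$, and it does not lift to characteristic zero. The orders of these torsion groups for two large values of $r$ determine $\lambda(\mZ)$, the number of split lifts of $\rho_0$ unramified outside $\Sigma$, of all $p$-adic weights and counted with multiplicity.

Next let $\rho_0$ be the reduction of a tetrahedral, octahedral or icosahedral weight one form of level prime to $p\geq7$, with distinct Frobenius eigenvalues at $p$. This form is a point of $R^{\rm split}$ with $\kappa=1$, so $[1+p]-1$ divides $\mZ$. Hence the order in Theorem \ref{order}(i) is at least $\#\Oo/(\psi(1+p)-1)$. If equality holds for a single wild $\psi$, then $\mZ$ is $[1+p]-1$ times a unit. In that case Greenberg's conjecture holds for every form of weight $k\geq2$ belonging to $\T_\fm$.

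Finally, consider the residually reducible setting of \cite{BK}. Let $\chi$ be the character of an imaginary quadratic field of discriminant $-N$ in which $p\geq7$ is inert and whose class number is divisible by $p$. We do not assume that the class group is cyclic. A class group character of order $p$ gives a weight one form congruent to an Eisenstein series. Its two $p$-stabilisations are exchanged by $\iota$, so they are points of $\Tone$. By Theorem \ref{control}, the corresponding Eisenstein maximal ideals occur in $H^0(\mX,\mL_\psi/\varpi)$ for every non-trivial $\psi$ of $p$-power order. None of these classes lifts to characteristic zero. Indeed, a weight one eigenform lifting the eigenvalues would be induced from a quadratic field in which $p$ splits, while its reduction $1\oplus\chi$ forces that field to be the one cut out by $\chi$.

\end{document}
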